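\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newcommand{\R}{\mathbb R}
\title{\bf The exact threshold for positive solutions of scaling invariant elliptic equations with mixed reaction terms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\small{\bf Abstract.} For every $N\geq2$ and $p>1$ we show that there is a number $M_c$ such that $-\Delta u=u^p+M|\nabla u|^{\frac{2p}{p+1}}$ has a positive solution in $\R^N$ if and only if $M\leq M_c$. When $M=M_c$ this solution is radial and unique up to translation and scaling. No symmetry, bound or decay is assumed. In the radial case this proves conjectures of Bidaut-V\'eron, Garc\'ia-Huidobro and V\'eron. We also prove that for $M\ne0$ the associated planar system has at most one cycle.}

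\tableofcontents

\section{Introduction}

This article is concerned with the positive $C^2$ solutions of
\begin{equation}\label{eq}
-\Delta u=u^p+M|\nabla u|^q,\qquad q=\frac{2p}{p+1},
\end{equation}
where $p>1$, $M\in\R$, and the dimension is $N\geq 2$. We put
\[
a=\frac2{p-1},
\]
and we read $\frac N{N-2}$ and $\frac{N+2}{N-2}$ as $\infty$ when $N=2$. The scaling $u\mapsto\lambda u(\lambda^{1/a}\,\cdot)$ preserves \eqref{eq}, so the size of $M$ cannot be normalized.

Let $V$ be the radial solution with $V(0)=1$, $V'(0)=0$, and let $V_\lambda(r)=\lambda V(\lambda^{1/a}r)$. It is called a \emph{ground state} if it stays positive on $[0,\infty)$. The function $Xr^{-a}$ solves \eqref{eq} when
\begin{equation}\label{roots}
X^{p-1}+Ma^qX^{q-1}=a(N-2-a).
\end{equation}
This equation has at most two positive roots. We call $X_2$ the largest one, and $X_1$ the other one if there are two. We shall also need the constants
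\[
\mu^*(1)=(p+1)\Big(\frac{p+1}{2p}\Big)^{\frac p{p+1}},\qquad
\overline M=\frac{(p+1)((N-2)p-N-2)}{(4p)^{\frac p{p+1}}((N-2)(p-1)^2+4)^{\frac1{p+1}}}.
\]

The study of ground states for $M<0$ began with Chipot and Weissler \cite{CW}, who settled the one-dimensional case. It was continued in \cite{SZ,FQ,Vo}. Bidaut-V\'eron, Garc\'ia-Huidobro and V\'eron \cite[Theorems A, B, C]{BGV} treated both signs of $M$. They showed that ground states exist below a first value of $M$ and do not exist above a second one. These values are $\tilde M_{min}\leq\tilde M_{max}$ if $p>\frac{N+2}{N-2}$, and $-\tilde\mu_{max}\leq-\tilde\mu_{min}$ if $p<\frac{N+2}{N-2}$. They left the interval between them undecided and conjectured that it reduces to a point. Our first result confirms this for all $N$ and $p$, and gives the behaviour of every ground state.

\begin{thmA}
Let $N\geq2$ and $p>1$. There exists a number $M_c=M_c(N,p)>-\mu^*(1)$, with the same sign as $(N-2)p-(N+2)$, such that the following holds.

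\noindent 1- If $M>M_c$, there is no ground state.

\noindent 2- If $M=M_c$, then $V$ is a ground state and, as $r\to\infty$,
\[
\begin{array}{ll}
r^{N-2}V(r)\to c>0&\text{if }p>\frac N{N-2},\\[1mm]
r^{N-2}(\ln r)^{N-1}V(r)\to\frac1{N-2}\big(\frac{N-1}{|M|}\big)^{N-1}&\text{if }p=\frac N{N-2},\\[1mm]
r^aV(r)\to X_1&\text{if }p<\frac N{N-2}.
\end{array}
\]

\noindent 3- If $M<M_c$, then $V$ is a ground state and $r^aV(r)\to X_2$, except when $p>\frac{N+2}{N-2}$ and $\overline M<M<M_c$. In that case the trajectory of $V$ tends to the unique cycle of Theorem D.
\end{thmA}

Thus $\tilde M_{min}=\tilde M_{max}=M_c$ in the first range, and $\tilde\mu_{min}=\tilde\mu_{max}=-M_c$ in the second.

Without symmetry, the case $M=0$ is covered by the theorems of Gidas and Spruck \cite{GS} and of Caffarelli, Gidas and Spruck \cite{CGS}. For $M\neq0$, nonexistence was known in the following ranges:
\begin{itemize}
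\item for $M$ large, and for $|M|$ small when $p<\frac{N+2}{N-2}$ \cite{BGV2};
\item for $p<\frac N{N-2}$, as long as \eqref{roots} has no positive root \cite{AGQ,BGV2};
\item for $M>0$ and $p\leq\frac{N+2}{N-2}$, by Ma, Wu and Zhang \cite{MWZ}.
\end{itemize}
Liu and Shi \cite{LS} recently extended the last result to other exponents $q$. They also found the exact solvability region for $(p,q)$ near $(\frac{N+2}{N-2},\frac{N+2}{N-2})$, a point which is not on the curve $q=\frac{2p}{p+1}$. On this curve we obtain the optimal range for every $p$.

\begin{thmB}
Let $N\geq2$ and $p>1$. Equation \eqref{eq} has a positive solution in $\R^N$ if and only if $M\leq M_c$. If $M>M_c$, there is $C=C(N,p,M)$ such that every positive solution in a domain $\Omega\neq\R^N$ satisfies
\begin{equation}\label{univ}
u(x)\leq C\,{\rm dist}(x,\partial\Omega)^{-a},\qquad|\nabla u(x)|\leq C\,{\rm dist}(x,\partial\Omega)^{-a-1}.
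\end{equation}
\end{thmB}

The functions $V_\lambda$ show that \eqref{univ} fails when $M\leq M_c$. At the threshold there is a complete classification. For $p=\frac{N+2}{N-2}$ it is the one of \cite{CGS}.

\begin{thmC}
Let $N\geq2$, $p>1$ and $M=M_c$. Every positive solution of \eqref{eq} in $\R^N$ has the form $V_\lambda(|x-z|)$ for some $\lambda>0$ and $z\in\R^N$.
\end{thmC}

Adding a dummy variable, we see from Theorems B and C that $M_c(N,p)$ is strictly increasing in $N$.

A \emph{cycle} is the trajectory of a positive radial solution in $\R^N\setminus\{0\}$ for which $r^au(r)$ is a nonconstant periodic function of $\ln r$. The uniqueness of cycles is stated as an open problem in \cite{BGV}, where it is also conjectured that there is none in dimension two.

\begin{thmD}
Let $p>1$ and $M\neq0$. If $N=2$ there is no cycle. If $N\geq3$ there is at most one; as $r$ increases it is attracting if $M>0$ and repelling if $M<0$.
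\end{thmD}

We have no closed formula for $M_c$ when $p\ne\frac{N+2}{N-2}$. We do not classify nonradial solutions for $M<M_c$, and we do not study the further thresholds $\hat\mu_{min},\hat\mu_{max}$ of \cite{BGV}, which concern singular solutions.

The main difficulty in Theorem A is that the vector field does not rotate monotonically with $M$. We recover a comparison principle by combining the change of $M$ with a suitable dilation of the phase plane. For Theorem D we adapt the method of Zhang Zhifen \cite{ZZ} for Li\'enard systems.

For Theorems B and C we compare $|\nabla u|$ with the slope of a radial profile at the same height. This kind of comparison is known for semilinear equations; see \cite{ABM,EGM} and the work of Sun \cite{Sun}. Related auxiliary functions are used in \cite{WYZ} for a product nonlinearity. Our profiles solve the radial equation in a dimension slightly larger than $N$, and they need not be explicit. We also use the doubling lemma of Pol\'a\v cik, Quittner and Souplet \cite{PQS}. The proof of Theorem C contains a neck analysis in the spirit of Schoen's Harnack inequality. For other critical equations, see \cite{YZ} and \cite{MA}; the latter also combines a sharp gradient bound with a proof that the maximum is attained.

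\section{General properties of the radial system}

\subsection{Reduction to an autonomous system}

For real $n\geq2$ and $\epsilon\geq0$, let $W=W_{n,M,\epsilon}$ solve
\begin{equation}\label{ode}
-W''-\frac{n-1}rW'=|W|^{p-1}W+M|W'|^q\quad(r>\epsilon),\qquad W(\epsilon)=1,\quad W'(\epsilon)=0,
\end{equation}
and put $W=1$ on $[0,\epsilon]$. Thus $V=W_{N,M,0}$. The integral form of \eqref{ode} and Gronwall's lemma show that $W$ depends continuously on $(n,M,\epsilon)$, in $C^1$ on compact intervals.

Let $R\leq\infty$ be the first zero of $W$. Since $W''<0$ at any critical point where $W>0$, we have $W'<0$ on $(\epsilon,R)$. There $W'$ is bounded, because $-d(W'^2)/dW\leq C(1+W'^2)$. If $R<\infty$, then $W'(R)<0$ by uniqueness. If $R=\infty$, then $W\to0$; otherwise the translates of $W$ would converge to a positive constant solution. We may therefore use the variables
\[
\tau=-\ln W\in(0,\infty),\qquad k=W|W'|^{-\frac2{p+1}},\qquad w=-\frac W{rW'}.
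\]
Set $\beta=\frac2{p+1}$, $w_0=\frac1a$, $\omega=w-w_0$ and
\[
g(k)=k^{p+1}+Mk+1-(n-2)w_0,\qquad E=(n-1)\omega-g(k).
\]
With a dot for $d/d\tau$, equation \eqref{ode} becomes
\begin{equation}\label{sys}
\dot k=\beta kE,\qquad\dot w=w(E-\omega).
\end{equation}
Moreover, with $\xi=r^aW$,
\begin{equation}\label{aux}
\dot r=wr,\qquad \xi^{p-1}=\frac{k^{p+1}}{w^2},\qquad\dot\xi=a\omega\xi,\qquad
\dot E=(n-1)w(E-\omega)-\beta kg'(k)E.
\end{equation}
As $\tau\to0$, both $k$ and $w$ tend to $\infty$, and
\begin{equation}\label{start}
\frac w{k^{p+1}}=\frac{|W'|}{rW^p}\to\frac1n\ \text{ if }\epsilon=0,\qquad\frac w{k^{p+1}}\to0\ \text{ if }\epsilon>0.
\end{equation}
In particular $\omega>0$ and $E<0$ for small $\tau$.

The function $g$ is strictly convex. If $I=\{k>0:g(k)<0\}$ is not empty, we write $I=(k_1,k_2)$ with $k_1\geq0$. We put $\alpha=\max\{a,n-2\}$. Note that $k_1>0$ exactly when $g(0)>0$, that is when $a>n-2$. The equilibria in the open quadrant are the points of the line $w=w_0$ where $g=0$. For $n=N$ they correspond to the roots of \eqref{roots}, through $X^{p-1}=a^2k^{p+1}$.

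\subsection{The three types of trajectories}

We say that $W$ is
\begin{itemize}
\item \emph{crossing} if $R<\infty$, in which case $(k,w)\to(0,0)$;
\item \emph{critical} if $I\neq\emptyset$ and $(k,w)\to(k_1,1/\alpha)$;
\item \emph{slow} if $I\neq\emptyset$ and $(k,w)$ stays in a compact subset of $\{k>k_1,\ w>0\}$ for $\tau\geq1$.
\end{itemize}

\begin{lemma}\label{types}
Every $W$ is of exactly one of these types. Furthermore:

\noindent(i) If $W$ is crossing or critical, then $E<0$ for all $\tau$. There is $k_*>0$ such that $\omega$ has the sign of $k-k_*$ along the trajectory, and $g>0$ on $[k_*,\infty)$.

\noindent(ii) If $W$ is slow, then either $E$ has a first zero, at which $k\in I$, or $E<0$ for all $\tau$ and $(k,w)\to(k_2,w_0)$.

\noindent(iii) To be crossing and to be slow are open conditions on $(n,M,\epsilon)$.
\end{lemma}

\begin{proof}
\emph{Step 1: $E$ has a first zero $\tau_1$.} At $\tau_1$ we have $\dot E=-(n-1)w\omega\geq0$, and $\omega\neq0$ since the point is not an equilibrium. Hence the zero is simple and $g(k(\tau_1))=(n-1)\omega<0$.

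The arc $\tau\leq\tau_1$ is a graph $w=\gamma(k)$ over $[k(\tau_1),\infty)$, and $E>0$ on the vertical half-line above its endpoint. So the trajectory afterwards stays in $\{k\geq k(\tau_1),\ w\geq\gamma(k)\}$. By \eqref{aux}, $\xi$ increases when $w>w_0$, and $\xi^{p-1}\geq k(\tau_1)^{p+1}/w_0^2$ when $w\leq w_0$. Thus $\xi$ is bounded below, that is $w\leq Ck^{(p+1)/2}$ for $\tau\geq\tau_1$. This gives $E<0$ when $k$ is large. Hence $k$ and $w$ are bounded and $W$ is slow.

In the remaining steps $E<0$ for all $\tau$, so $k$ decreases to a limit $k_\infty\geq0$. We have $g>0$ as long as $\omega\geq0$. Also $\omega$ vanishes at most once, because $\dot\omega=wE<0$ at its zeros.

\emph{Step 2: $\omega>0$ for all $\tau$.} Then $w$ decreases and $\xi$ increases. Hence $k_\infty>0$ and the trajectory tends to the equilibrium $(k_\infty,w_0)$. By \eqref{aux}, $\dot E\leq((n-1)w-\beta kg')E$. Since $E$ tends to $0$ from below, $\beta k_\infty g'(k_\infty)\geq(n-1)w_0$. Therefore $k_\infty=k_2$ and $W$ is slow. The linearization at $(k_2,w_0)$ has determinant $\beta w_0k_2g'(k_2)>0$ and trace $(n-2)w_0-\beta k_2g'(k_2)<0$, so this point is a hyperbolic sink.

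\emph{Step 3: $\omega$ vanishes at $k=k_*$.} Afterwards $0<w<w_0$. If $k_\infty>0$, then $E=0$ on the limit set, which is invariant. So $w$ has a limit $w_\infty\le w_0$, and $\dot w/w\to w_0-w_\infty$. As $w$ is bounded, $w_\infty=w_0$ and $g(k_\infty)=0$.

If $k_\infty=0$, then $\dot w/w=(n-2)w-1+o(1)$. Either $w\to0$ exponentially, and then $R<\infty$ by \eqref{aux}, or $n>2$ and $w\to\frac1{n-2}\leq w_0$.

Suppose that $R=\infty$. If $w\to w_0$, then $\dot w>0$ at arbitrarily large times, and at these times $g<(n-2)\omega\leq0$. If $w\to\frac1{n-2}<w_0$, then $g(0)<0$. In both cases $k_\infty$ is the left endpoint of $I$, and $W$ is critical.

Finally, (iii) holds because a simple zero of $W$, a simple zero of $E$, and convergence to a hyperbolic sink all persist under perturbation.
\end{proof}

\subsection{A comparison result}

\begin{lemma}\label{comp}
Assume that $W_{N,M,0}$ is crossing or critical. If $M'\geq M$, $\epsilon\geq0$ and $(M',\epsilon)\neq(M,0)$, then $W_{N,M',\epsilon}$ is crossing.
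\end{lemma}

\begin{proof}
The trajectory of $W_{N,M,0}$ is a graph $w=\gamma(k)$ over $(k_\infty,\infty)$, where $k_\infty$ is $0$ or $k_1$. We write $g$ for $g_M$. On this graph,
\[
E_\gamma:=(N-1)(\gamma-w_0)-g<0.
\]
Suppose that $W=W_{N,M',\epsilon}$ is not crossing. Then $\{g_{M'}<0\}=(k_1',k_2')$ is a nonempty subset of $I$, and $k_2'\leq k_2<k_*$. Since $g_{M'}(k_2')=0<g(k_*)\leq g_{M'}(k_*)$, there is $\theta\in(k_2'/k_*,1]$ such that
\[
g_{M'}(\theta k_*)=g(k_*),
\]
and $\theta<1$ if $M'>M$.

Along $W$ we replace $k$ by $k/\theta$. The new trajectory solves \eqref{sys} with $\tilde g(k)=g_{M'}(\theta k)$ in place of $g$; let $\tilde E$ be the corresponding $E$. By the choice of $\theta$,
\[
\tilde g(k)-g(k)=(1-\theta^{p+1})\,k\,(k_*^p-k^p).
\]
Hence $(\gamma-w_0)(\tilde g-g)\leq0$ by Lemma \ref{types}(i). The interval $\tilde I=\{\tilde g<0\}$ lies in $(0,k_*)$, where $\tilde g\geq g$, so $\tilde I\subset I$.

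As long as $k>k_\infty$, put $Z=\ln(w/\gamma(k))$ along the new trajectory. From \eqref{sys},
\begin{equation}\label{Z}
\dot Z=\frac{g\,(w-\gamma)-(\gamma-w_0)(\tilde g-g)}{E_\gamma}\leq\frac{g\gamma}{E_\gamma}(e^Z-1).
\end{equation}
By \eqref{start}, $Z<0$ for small $\tau$. Therefore $Z$ stays negative, and it decreases while $k\in I$.

At a first zero of $\tilde E$ we would have $k\in\tilde I$, hence $\tilde E<E_\gamma<0$, which is absurd. So by Lemma \ref{types}, $k$ decreases to an endpoint $\tilde k$ of $\tilde I$, and $k_\infty\leq\tilde k<k_*$. If $\tilde k>k_\infty$, then $w\to w_0>\gamma(\tilde k)$, contrary to $Z<0$. If $\tilde k=k_\infty$, then $W$ is critical and $w\to1/\alpha\geq\gamma(k_\infty+)$, so $\liminf Z\geq0$. This is also impossible, since $Z$ is negative and eventually decreasing.
\end{proof}

\section{Study of ground states}

\subsection{The critical value of $M$}

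\begin{proposition}\label{thr}
There is $M_c>-\mu^*(1)$ such that $V$ is slow for $M<M_c$, critical for $M=M_c$, and crossing for $M>M_c$.
\end{proposition}

\begin{proof}
For $M=-\mu^*(1)$, the minimum of $k^{p+1}+Mk$ is $-\frac{p+1}2$. If it is reached at $\bar k$, then $\bar k\in I$, and $E=(N-1)w>0$ on the line $k=\bar k$. The trajectory cannot cross this line, so $V$ is slow.

Next let $M>0$, assume that $V$ is a ground state, and put $s=-V'$. The function $y=r^{N-1}s$ satisfies $y'\geq Mr^{-(N-1)(q-1)}y^q$. Integration over $(r,2r)$ gives $s\leq C(Mr)^{-a-1}$, hence $V\leq CM^{-a-1}r^{-a}$, with $C$ independent of $M$. At $r_0=\frac12M^{-1/q}$ this bound tends to $0$ as $M\to\infty$. On the other hand $s'\leq1+Ms^q$ gives $s\leq2r$ on $[0,r_0]$, so $V(r_0)\geq1-r_0^2$. Thus $V$ is crossing for large $M$.

The slow and the crossing values of $M$ form disjoint nonempty open sets, so some $M_c$ is critical. By Lemma \ref{comp}, every larger value is crossing. Every smaller value is slow, since otherwise the same lemma would make $M_c$ crossing.
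\end{proof}

\begin{proof}[Proof of Theorem A-1 and A-2]
For $M=0$ it is classical \cite{JL} that $V$ changes sign if $p<\frac{N+2}{N-2}$, that $V=(1+\frac{r^2}{N(N-2)})^{-\frac{N-2}2}$ if $p=\frac{N+2}{N-2}$, and that $r^aV\to X_2$ if $p>\frac{N+2}{N-2}$. These solutions are crossing, critical and slow respectively. This gives the sign of $M_c$.

Let $M=M_c$. If $p<\frac N{N-2}$, then $k_1>0$ and \eqref{aux} gives $r^aV\to X_1$. If $p>\frac N{N-2}$, then $E\to\frac1{N-2}-w_0<0$, so $k\to0$ exponentially in $\tau$. We conclude from
\[
\frac d{d\tau}\ln\frac{r^{N-2}V}w=k^{p+1}+Mk.
\]
If $p=\frac N{N-2}$, then $g(0)=0$, $\beta=\frac{N-2}{N-1}$, and
\[
\frac d{d\tau}\Big(\frac wk\Big)=-\frac{wg}{(N-1)k}\to\frac{|M|}{(N-1)(N-2)}.
\]
Hence $k\sim\frac{N-1}{|M|\tau}$. The result follows since $\tau\sim(N-2)\ln r$ and $r^{N-2}V=k^{N-1}w^{2-N}$.
\end{proof}

\subsection{Uniqueness of the cycle}

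In this subsection $g$ is frozen at its value for $n=N$. We still allow the number $n$ in $E=(n-1)\omega-g$ to vary near $N$. We use standard facts on planar systems, for which see \cite{Pe}.

In the coordinates $(\ln k,\ln w)$ the divergence of \eqref{sys} is
\[
(n-2)\omega-2g(k)+\ell(k),\qquad\text{where }\ \ell(k)=qMk+2g(0)+(n-2)w_0.
\]
On a cycle $\oint\omega\,d\tau=\oint g\,d\tau=0$, so its characteristic exponent is $\oint\ell\,d\tau$. As in Step 1 of Lemma \ref{types}, the minimum of $k$ on a cycle belongs to $I$. So all cycles lie in $\{k>k_1\}$ and surround $P=(k_2,w_0)$, the only equilibrium of this region. The linearization at $P$ has positive determinant and trace $\ell(k_2)$.

\begin{lemma}\label{nocycle}
If $N\geq3$ and $\ell$ has no zero in $I$, there is no cycle.
\end{lemma}

\begin{proof}
By Jensen's inequality, the mean value of $k$ on a cycle belongs to $I$. Since $\ell$ is affine, every cycle is hyperbolic and its exponent has the sign of $\ell$ on $I$. If $\ell(k_2)\neq0$, then $P$ and the innermost cycle would be both attracting or both repelling, which is impossible. If $\ell(k_2)=0$, a small change of $n$ keeps the cycle and removes the zero of $\ell$ from $\overline I$. We are then in the first case.
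\end{proof}

Now assume that $M\neq0$ and $\ell(k)=qM(k-k_0)$ with $k_0\in I$. For a cycle $\Gamma$ put $\mathcal J(\Gamma)=\oint_\Gamma(k-k_0)\,d\tau$.

\begin{lemma}\label{nested}
If a cycle $\Gamma_1$ lies inside a cycle $\Gamma_2$ and $\mathcal J(\Gamma_1)\leq0$, then $\mathcal J(\Gamma_2)<\mathcal J(\Gamma_1)$.
\end{lemma}

\begin{proof}
By convexity, $g(k)-(k-k_0)g'(k)\leq g(k_0)<0$. Hence $\chi=(k-k_0)/g$ is decreasing on $I$ and on $(k_2,\infty)$. Let $k^-=\min_{\Gamma_1}k\in I$ and $f=k-k_0-\chi(k^-)g$. Then $\mathcal J(\Gamma_i)=\oint_{\Gamma_i}f\,d\tau$. We have $f<0$ on $(k_1,k^-)$ and $f>0$ on $(k^-,k_2]$. Since $\mathcal J(\Gamma_1)\leq0$, $f$ has a first zero $k^+>k_2$, and $k^+<\max_{\Gamma_1}k$. Beyond $k^+$ the function $f/g$ is negative and decreasing.

A cycle meets a transversal at most once. So each $\Gamma_i$ consists of two graphs over $k$, an upper one where $E>0$ and a lower one where $E<0$. We compare the two integrals in three regions.

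The region $k<k^-$ meets only $\Gamma_2$, and contributes a negative amount.

In $k^-<k<k^+$ we have $f>0$ and $d\tau=|dk|/(\beta k|E|)$. For equal $k$, $|E|$ is larger on each arc of $\Gamma_2$ than on the corresponding arc of $\Gamma_1$. So $\Gamma_2$ contributes less.

In $k>k^+$ we use $\eta=\ln w-\frac{n-2}{\beta(n-1)}\ln k$, which satisfies $\dot\eta=-g/(n-1)<0$. The arc of $\Gamma_i$ is a graph $k=K_i(\eta)$ and contributes $(n-1)\int(f/g)(K_i(\eta))\,d\eta$. The interval of definition of $K_2$ contains that of $K_1$, and $K_2>K_1$ on the latter. Again $\Gamma_2$ contributes less.
\end{proof}

\begin{proof}[Proof of Theorem D]
If $N=2$, the function $\int_1^k\frac{g(s)}{\beta s}\,ds+w-w_0\ln w$ has derivative $-g^2$ along \eqref{sys}. So there is no cycle.

Let $N\geq3$ and assume that there is a cycle. By Lemma \ref{nocycle}, $k_0\in I$. We reverse the time if $M<0$. Then $P$ is a source, and the exponent of a cycle is $q|M|\mathcal J$. The innermost cycle $\Gamma$ attracts from inside, so $\mathcal J(\Gamma)\leq0$. By Lemma \ref{nested} every other cycle is attracting. Two consecutive cycles cannot both attract the region between them. It is therefore enough to show that $\Gamma$ attracts from outside.

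Let $d(s,n)$ be the displacement of the return map on a transversal, with $s=0$ on $\Gamma$ and $s$ increasing outwards. It is analytic. If $\Gamma$ does not attract from outside, then $d(s,N)>0$ for all small $s\neq0$. In the coordinates $(\ln k,\ln w)$, the determinant of the field and its derivative in $n$ is $\beta\omega^2$. Up to sign, $\partial_nd(0,N)$ is the integral of this determinant along $\Gamma$ against a positive weight, so it is not zero.

Fix a small $s_0>0$. For a suitable $n$ near $N$ we get $d(\pm s_0,n)>0>d(0,n)$. Then $d(\cdot,n)$ has zeros $s_1<0<s_2$ with $\partial_sd(s_1,n)\leq0\leq\partial_sd(s_2,n)$. The corresponding cycles satisfy $\mathcal J(\Gamma_1)\leq0\leq\mathcal J(\Gamma_2)$, which contradicts Lemma \ref{nested}.
\end{proof}

\begin{proof}[Proof of Theorem A-3]
Since $V$ is slow, the Poincar\'e--Bendixson theorem shows that its trajectory tends to $P$ or to a cycle. If $M<0$, the second case is excluded by Theorem D.

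If $0\leq M<M_c$, then $p>\frac{N+2}{N-2}$. Here $k_2$ decreases with $M$, so $Mk_2=-g(0)-k_2^{p+1}$ and $\ell(k_2)$ increase. Solving $g(k_2)=\ell(k_2)=0$ gives $M=\overline M>0$. If $M\leq\overline M$, then $\ell<0$ on $I$ and there is no cycle by Lemma \ref{nocycle}. If $M>\overline M$, then $P$ is a source and the limit is the cycle.
\end{proof}

\section{Study of general solutions when $M\geq M_c$}

For a positive solution $u$ we write $u^z(x)=u(z)^{-1}u(z+u(z)^{-1/a}x)$. This is again a solution, and $u^z(0)=1$.

\subsection{Local estimates}

We use the doubling lemma of \cite{PQS} in the following form.

\begin{lemma}\label{doub}
Let $J>0$, $h(y)>0$, and let $h\geq0$ be continuous on the closure of $B=B(y,2J/h(y))$. Then there is $z$ such that $h(z)\geq h(y)$, $B(z,J/h(z))\subset B$, and $h\leq2h(z)$ in $B(z,J/h(z))$.
\end{lemma}

Indeed, if a point does not have the last property, we move to a point of its ball where $h$ has more than doubled. The process stays in $B$ and must stop.

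\begin{lemma}\label{loggrad}
If $u$ is a positive solution in $B(y,L)$ and $u\leq AL^{-a}$, then $|\nabla u(y)|\leq Cu(y)/L$, with $C=C(N,p,M,A)$.
\end{lemma}

\begin{proof}
By scaling we take $L=1$. Suppose that $h_j=|\nabla\ln u_j|$ satisfies $h_j(y)\to\infty$. Let $z_j$ be given by Lemma \ref{doub} with $J=h_j(y)/4$, and put $l_j=1/h_j(z_j)$ and $v_j(x)=u_j(z_j+l_jx)/u_j(z_j)$. Then $|\nabla\ln v_j|\leq2$ on balls which exhaust $\R^N$, $v_j(0)=|\nabla v_j(0)|=1$, and
\begin{equation}\label{resc}
-\Delta v_j=\varepsilon_j^{p-1}v_j^p+M\varepsilon_j^{q-1}|\nabla v_j|^q,
\end{equation}
where $\varepsilon_j=l_j^au_j(z_j)\to0$. A subsequence converges in $C^1_{loc}$ to a positive nonconstant harmonic function in $\R^N$, which is impossible.
\end{proof}

By this lemma and elliptic estimates, a locally bounded sequence of positive solutions in a domain has a subsequence which converges in $C^2_{loc}$. The limit is zero or a positive solution.

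\subsection{A sharp gradient estimate}

Let $M\geq M_c$. By Lemma \ref{comp}, $W_{N,M,1/i}$ is crossing for every integer $i\geq1$. Since this is an open condition, we can choose $n_i\in(N,N+1/i)$ such that
\[
W_i:=W_{n_i,M,1/i}\ \text{ is crossing.}
\]
Then $W_i\to V$ in $C^1$ on compact intervals where $V>0$. Put $W_{i,\lambda}(r)=\lambda W_i(\lambda^{1/a}r)$. We define the slopes as functions of the height by
\[
S_{i,\lambda}(W_{i,\lambda}(r))=-W_{i,\lambda}'(r),\qquad S_\lambda(V_\lambda(r))=-V_\lambda'(r).
\]
Then $S_{i,\lambda}(t)=\lambda^{\frac{p+1}2}S_{i,1}(t/\lambda)$ is continuous on $[0,\lambda]$ and positive on $[0,\lambda)$. As $i\to\infty$, it tends to $S_\lambda$ locally uniformly in $(0,\lambda)$, and both functions vanish at $t=\lambda$. By Lemma \ref{types}(i), $k$ decreases along $W_i$ and $V$. This means that $S_{i,\lambda}(t)$ and $S_\lambda(t)$ increase with $\lambda$.

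\begin{lemma}\label{touch}
Let $u$ be a solution with $0<u<\lambda$ and $|\nabla u|\leq S_{i,\lambda}(u)$ near a point $x_0$. Then the last inequality is strict at $x_0$.
\end{lemma}

\begin{proof}
Suppose that equality holds. Then $\nabla u(x_0)\ne0$, so $u$ is smooth near $x_0$. Write $W=W_{i,\lambda}$, $n=n_i$ and $u=W(\rho)$. The function $\zeta=|\nabla\rho|^2$ has a local maximum at $x_0$, equal to $1$. Equation \eqref{eq} reads $\Delta\rho=F(\rho,\zeta)$, where
\[
F(r,\zeta)=-\frac{W''(r)\zeta+W(r)^p+M|W'(r)|^q\zeta^{q/2}}{W'(r)},\qquad F(r,1)=\frac{n-1}r.
\]
At $x_0$ we have $D^2\rho\,\nabla\rho=\frac12\nabla\zeta=0$, hence $|D^2\rho|^2\geq(\Delta\rho)^2/(N-1)$. Bochner's formula gives, at this point,
\[
0\geq\frac12\Delta\zeta=|D^2\rho|^2+\partial_rF(\rho,1)\geq\frac{(n-1)^2}{(N-1)\rho^2}-\frac{n-1}{\rho^2}.
\]
The right-hand side is positive because $n>N$, a contradiction.
\end{proof}

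\begin{proposition}\label{grad}
1- Let $M\geq M_c$, and let $u$ be a positive solution in $\R^N$ with $m=\sup u<\infty$. Then $|\nabla u|\leq S_m(u)$. If $u(z)=m$ for some $z$, then $M=M_c$ and $u=V_m(|\cdot-z|)$.

\noindent 2- Let $M=M_c$, and let $u$ be a positive solution near a closed ball $B$, with $\max_Bu\geq1$ and $u<1$ on $\partial B$. Then $|\nabla u|\geq S_1(u)$ at some point of $\partial B$.
\end{proposition}

\begin{proof}
1- By Lemma \ref{loggrad}, $\nabla u$ is bounded. Fix $i$. Since $S_{i,1}(0)>0$, the inequality $|\nabla u|\leq S_{i,\lambda}(u)$ holds in $\R^N$ for large $\lambda$. Let $\lambda_0$ be the least $\lambda\geq m$ for which it holds. If $\lambda_0>m$, then $\inf(S_{i,\lambda_0}(u)-|\nabla u|)=0$. So suitable translates of $u$ converge to a solution $v\leq m$ with
\[
|\nabla v|\leq S_{i,\lambda_0}(v),\qquad|\nabla v(0)|=S_{i,\lambda_0}(v(0))>0.
\]
Then $v$ is positive, and Lemma \ref{touch} is contradicted. Hence $\lambda_0=m$, and we let $i\to\infty$.

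Assume that $u(z)=m$. The continuous function $\rho=V_m^{-1}(u)$ vanishes at $z$, and $|\nabla\rho|\leq1$ wherever $\rho>0$. Hence $\rho(x)\leq|x-z|$. This means that $u\geq V_m(|\cdot-z|)$ in the ball where the latter is positive, with equality at the centre. The difference solves a linear elliptic equation with locally bounded coefficients, so it vanishes by the strong maximum principle. As $u>0$, the ball is $\R^N$ and $M=M_c$.

2- Suppose that $|\nabla u|<S_1(u)$ on $\partial B$, and let $m=\max_Bu=u(z)$. For large $i$ we have $|\nabla u|<S_{i,\lambda}(u)$ on $\partial B$ for all $\lambda\geq1$. We decrease $\lambda$ as above; a first contact with $\lambda>m$ would be interior, which Lemma \ref{touch} excludes. So $|\nabla u|\leq S_m(u)$ in $B$ and, as above, $u=V_m(|\cdot-z|)$ in $B$. Then $|\nabla u|=S_m(u)\geq S_1(u)$ on $\partial B$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
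For $M\leq M_c$ the function $V$ is a positive solution. Let $M>M_c$. There is no bounded positive solution in $\R^N$. Indeed, its translates along a maximizing sequence would converge to one which attains its maximum, against Proposition \ref{grad}-1.

Suppose that the first estimate in \eqref{univ} fails. Then there are positive solutions $u_j$ in balls $B(y_j,d_j)$ with $d_j^au_j(y_j)\to\infty$. Apply Lemma \ref{doub} with $h=u_j^{1/a}$ and $J=d_jh(y_j)/4$, and call $z_j$ the point obtained. A subsequence of $u_j^{z_j}$ converges to a bounded positive solution in $\R^N$, which is impossible. The gradient estimate now follows from Lemma \ref{loggrad}. Using \eqref{univ} in large balls, we see that there is no positive solution in $\R^N$.
\end{proof}

\section{Classification when $M=M_c$}

In view of Proposition \ref{grad}-1, we must show that every positive solution in $\R^N$ attains a finite maximum. In this section $M=M_c$, $\alpha=\max\{a,N-2\}$, and we identify $V$ with $V(|x|)$. Since $V$ is critical, $rV'/V\to-\alpha$. Consequently
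\begin{equation}\label{regvar}
\frac{V(Rs)}{V(R)}\to s^{-\alpha}\ \text{ in }C^1_{loc}(0,\infty),\qquad\big(R^aV(R)\big)^{p-1}\to\alpha^2k_1^{p+1}\qquad\text{as }R\to\infty.
\end{equation}
By Lemma \ref{types}(i) and \eqref{aux}, we can fix $r_1$ such that $(r^aV)'<0$ on $[r_1,\infty)$. Thus $V_\lambda(r)$ decreases with $\lambda$ as long as $\lambda^{1/a}r\geq r_1$.

\subsection{A lower bound and a rigidity lemma}

\begin{lemma}\label{lower}
Let $u_j$ be positive solutions in $\R^N$ which converge locally uniformly to $V$, and let $\lambda>1$. Then $u_j\geq V_\lambda$ in $\{|x|\geq r_1\}$ for large $j$.
\end{lemma}

\begin{proof}
For large $j$ we have $u_j>V_\lambda$ on $|x|=r_1$. Fix such a $j$. For large $i$ we have $u_j>W_{i,\lambda}$ on this sphere, and $(r^aW_i)'<0$ at $r_1$. By Lemma \ref{types}(i), $r^aW_i$ then decreases until it vanishes. Extend $W_i$ by zero after that point. In $\{|x|\geq r_1\}$ the functions $W_{i,\mu}$, $\mu\geq\lambda$, have compact support, are nonincreasing in $\mu$, and vanish for large $\mu$.

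If $u_j\geq W_{i,\lambda}$ failed, some $W_{i,\mu}$ would touch $u_j$ from below at a point with $|x|>r_1$. This is impossible: since $n_i>N$ and $W_i'<0$, the function $W_{i,\mu}$ is a strict subsolution of \eqref{eq} at that point. We conclude by letting $i\to\infty$.
\end{proof}

The limit equation in a neck involves the function
\[
b(s)=(\alpha+1)s^2+\alpha\big(k_1^{p+1}+Mk_1s^q\big).
\]
If $k_1=0$, then $N\geq3$ and $b(s)=(N-1)s^2$. If $k_1>0$, then $\alpha=a$, $g(k_1)=0$ and $g'(k_1)<0$. These relations read $\alpha(k_1^{p+1}+Mk_1)=N-2-\alpha$ and $qMk_1>2(k_1^{p+1}+Mk_1)$. In both cases
\begin{equation}\label{b}
b(1)=N-1,\qquad b'(1)\geq2(N-1),\ \text{ with strict inequality if }N=2.
\end{equation}

\begin{lemma}\label{rigid}
There is $\delta\in(0,\frac14)$ with the following property. Let $\rho$ be a $C^2$ solution of $\rho\Delta\rho=b(|\nabla\rho|)$ in $\{0<|x|<1\}$ such that
\[
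(1-\delta)|x|\leq\rho\leq|x|,\qquad\Big|\nabla\rho-\frac x{|x|}\Big|\leq\delta,\qquad\max_{|x|=r}|\nabla\rho|\geq1\quad(0<r<1).
\]
Then $\rho\equiv|x|$.
\end{lemma}

\begin{proof}
Otherwise there are such solutions $\rho_j\not\equiv|x|$ with $\delta_j\to0$. By \eqref{b}, the function $\psi_j=|x|-\rho_j\geq0$ satisfies
\[
\rho_j\Delta\psi_j-\mathbf B_j\cdot\nabla\psi_j+\frac{N-1}{|x|}\psi_j=0,
\]
where $\mathbf B_j\to b'(1)x/|x|$ uniformly. By the strong maximum principle $\psi_j>0$.

Fix a unit vector $e$. By Harnack's inequality and $W^{2,s}$ estimates, a subsequence of $\psi_j(x/j)/\psi_j(e/j)$ converges in $C^1_{loc}(\R^N\setminus\{0\})$ to a positive solution of
\[
|x|^2\Delta\Psi-b'(1)\,x\cdot\nabla\Psi+(N-1)\Psi=0.
\]
The coefficient of $\Psi$ along a spherical harmonic of eigenvalue $\Lambda$ is a combination of the two powers $r^\nu$ with
\[
\nu^2-(b'(1)-N+2)\nu+N-1=\Lambda.
\]
For $\Lambda=0$, \eqref{b} shows that the roots satisfy $0<\nu_-<\nu_+$. The spherical mean of $\Psi$ is positive on $(0,\infty)$, so it equals $c_-r^{\nu_-}+c_+r^{\nu_+}$ with $c_\pm\geq0$. For $\Lambda>0$ the roots lie outside $[\nu_-,\nu_+]$. Since $\Psi>0$, each coefficient is bounded on $(0,\infty)$ by a multiple of the mean, so those with $\Lambda>0$ vanish. Hence $\Psi$ is radial and $\Psi_r>0$.

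It follows that $0<|\nabla\psi_j|\leq2\partial_r\psi_j$ on the sphere $|x|=1/j$, for large $j$. On this sphere
\[
|\nabla\rho_j|^2=1-2\partial_r\psi_j+|\nabla\psi_j|^2\leq1-(1-\delta_j)|\nabla\psi_j|<1,
\]
a contradiction.
\end{proof}

\subsection{Analysis of the neck}

We fix $\delta$ as in Lemma \ref{rigid}. Let $u_j$ be positive solutions in $\R^N$ with $u_j(0)=1$ and $u_j\to V$ in $C^1_{loc}$. Put $\rho_j=V^{-1}(u_j)$ where $u_j<1$. Let $R_j\leq\infty$ be the supremum of the radii $R$ such that
\begin{equation}\label{neckdef}
u_j<1\quad\text{and}\quad\Big|\nabla\rho_j-\frac x{|x|}\Big|<\delta\qquad\text{for }1\leq|x|\leq R.
\end{equation}
Then $R_j\to\infty$. In this annulus $u_j$ decreases along rays, and
\begin{equation}\label{rhob}
\big|\rho_j(x)-|x|\big|\leq\delta|x|+o(1).
\end{equation}
If $R_j<\infty$, then $|\nabla\rho_j-x/|x||=\delta$ at some point of the sphere $|x|=R_j$.

\begin{proposition}\label{neck}
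If $R_j<\infty$ for all $j$, then the maximum of $u_j$ on $\{|x|\leq\frac{21}{20}R_j\}$ tends to $\infty$.
\end{proposition}

\begin{proof}
Suppose that, along a subsequence, these maxima are at most $A$.

\emph{Step 1: there are $\sigma,C>0$ such that $u_j\leq CR_j^{-a}$ when $||x|-R_j|\leq\sigma R_j$.} Otherwise, along a subsequence, there are points $y_j$ with $|y_j|/R_j\to1$ and $R_j^au_j(y_j)\to\infty$. Lemma \ref{doub}, with $h=u_j^{1/a}$ and $J=(R_jh(y_j))^{1/2}$, gives points $y_j'=y_j+o(R_j)$. A subsequence of $u_j^{y_j'}$ converges to a bounded positive solution $v$ in $\R^N$. By Proposition \ref{grad}-1, $v^{z}\to V$ when $z$ runs along a maximizing sequence of $v$. A diagonal argument now gives points $z_j$ such that
\[
|z_j|/R_j\to1,\qquad\lambda_j:=u_j(z_j)\leq A,\qquad R_j^a\lambda_j\to\infty,\qquad u_j^{z_j}\to V.
\]
By Lemma \ref{lower} and the monotonicity of $V_\lambda$ in $\lambda$,
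\[
u_j(x)\geq V_{2\lambda_j}(|x-z_j|)\geq V_{2A}(|x-z_j|)\qquad\text{if }|x-z_j|\geq r_1\lambda_j^{-1/a}=o(R_j).
\]
Take $x_j=(1-t)R_jz_j/|z_j|$ with $0<t<\frac14$. By \eqref{regvar},
\[
\liminf u_j(x_j)/V(R_j)\geq(2A)^{1-\alpha/a}t^{-\alpha}.
\]
But \eqref{rhob} gives $\rho_j(x_j)\geq R_j/2$, so $\limsup u_j(x_j)/V(R_j)\leq2^\alpha$. This is a contradiction for small $t$.

\emph{Step 2: passage to the limit.} The functions $v_j(x)=u_j(R_jx)/V(R_j)$ solve \eqref{resc} with $\varepsilon_j=R_j^aV(R_j)$. By \eqref{regvar}, \eqref{neckdef} and \eqref{rhob}, $\ln v_j$ is bounded in $C^1$ on compact subsets of $\{0<|x|\leq1\}$. By Step 1 and Lemma \ref{loggrad}, this remains true in $\{0<|x|<1+\sigma/2\}$. Hence a subsequence of $v_j$ converges there in $C^2_{loc}$ to a positive function $v$. By \eqref{regvar},
\[
\rho_j(R_j\,\cdot)/R_j\to\rho:=v^{-1/\alpha}\quad\text{in $C^1$ on compact subsets of }\{0<|x|\leq1\}.
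\]
Since $\varepsilon_j^{p-1}\to\alpha^2k_1^{p+1}$, and $\alpha=a$ when $k_1>0$, the limit of \eqref{resc} is exactly $\rho\Delta\rho=b(|\nabla\rho|)$.

We check the other hypotheses of Lemma \ref{rigid}. The bounds $\rho\geq(1-\delta)|x|$ and $|\nabla\rho-x/|x||\leq\delta$ come from \eqref{rhob} and \eqref{neckdef}. Lemma \ref{lower} gives $v\geq\lambda^{1-\alpha/a}|x|^{-\alpha}$ for every $\lambda>1$, hence $\rho\leq|x|$. Finally $|\nabla u_j|=S_1(u_j)|\nabla\rho_j|$. So by Proposition \ref{grad}-2, each sphere $|x|=r$ with $1\leq r\leq R_j$ contains a point where $|\nabla\rho_j|\geq1$, and this passes to the limit.

Therefore $\rho\equiv|x|$. This is impossible, because $|\nabla\rho-x/|x||=\delta$ at some point of the unit sphere.
\end{proof}

\subsection{Proof of Theorem C}

Let $u$ be a positive solution in $\R^N$.

\emph{Step 1: the bounded case.} Choose $z_j$ with $u(z_j)\to\sup u$. The functions $u_j=u^{z_j}$ are uniformly bounded, and they converge to $V$ by Proposition \ref{grad}-1. By Proposition \ref{neck}, $R_j=\infty$ for some $j$. Then $u$ tends to $0$ at infinity, by \eqref{rhob}, so it attains its maximum. Proposition \ref{grad}-1 gives the conclusion.

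\emph{Step 2: monotonicity around almost maximal points.} Put $h=u^{1/a}$. Call $z$ a \emph{$J$-point} if $h\leq2h(z)$ in $B(z,J/h(z))$. We claim that there is $J$ with the following property. If $z$ is a $J$-point, $D\geq J/h(z)$ and $h\leq40h(z)$ in $B(z,D)$, then
\begin{equation}\label{mono}
(x-z)\cdot\nabla u(x)<0\qquad\text{for }\ \tfrac1{10}D\leq|x-z|\leq\tfrac9{10}D.
\end{equation}
If not, rescaling gives solutions $u_j$ and radii $D_j\geq j$ for which \eqref{mono} fails with $z=0$, while
\[
u_j(0)=1,\qquad u_j\leq2^a\ \text{ in }B(0,j),\qquad u_j\leq40^a\ \text{ in }B(0,D_j).
\]
By Step 1, a subsequence converges to some $V_m(|\cdot-y|)$. Hence $u_j^y\to V$, and we apply Proposition \ref{neck} to this sequence. Since $\frac{21}{20}\cdot\frac{19}{20}<1$, its neck, seen in the variables of $u_j$, extends beyond the distance $\frac{19}{20}D_j$ from $y$ for large $j$. So on $\frac1{10}D_j\leq|x|\leq\frac9{10}D_j$ the vector $-\nabla u_j$ is a positive multiple of a vector within $\delta+o(1)$ of $x/|x|$. This is a contradiction, and the claim is proved.

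\emph{Step 3: $u$ is bounded.} Suppose that it is not. By Lemma \ref{doub} there is a $J$-point $z_0$. Given a $J$-point $z_i$, let $D_i$ be its distance to the nonempty closed set $\{h\geq40h(z_i)\}$, attained at $y_i$. Then $D_i\geq J/h(z_i)$. Lemma \ref{doub} applied at $y_i$ gives a $J$-point $z_{i+1}$ such that
\[
h(z_{i+1})\geq40h(z_i),\qquad|z_{i+1}-y_i|\leq\frac{2J}{40h(z_i)}\leq\frac{D_i}{20}.
\]
Assume that $D_{i+1}\geq D_i/2$. Then \eqref{mono} holds for $z_i$ with $D=D_i$, and for $z_{i+1}$ with $D=D_i/2$. Consider the point of the segment $[z_i,z_{i+1}]$ at distance $D_i/4$ from $z_{i+1}$. It belongs to both annuli, so the derivative of $u$ along the segment is both negative and positive there. This is absurd.

Thus $D_{i+1}<D_i/2$ for all $i$. Since $|z_{i+1}-z_i|\leq\frac{21}{20}D_i$, the points $z_i$ converge, while $h(z_i)\to\infty$. This contradicts the continuity of $u$. Hence $u$ is bounded, and Step 1 completes the proof.\qed

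\end{document}
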